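\documentclass[12pt]{amsart}
\usepackage{amssymb}
\usepackage[margin=1.1in]{geometry}
\newcommand{\g}{\mathfrak g}
\newcommand{\h}{\mathfrak h}
\newcommand{\n}{\mathfrak n}
\newcommand{\C}{\mathbb C}
\newcommand{\Q}{\mathbb Q}
\newcommand{\al}{\alpha}
\newcommand{\la}{\lambda}
\newcommand{\La}{\Lambda}
\newcommand{\ep}{\epsilon}
\newcommand{\bl}{{\boldsymbol l}}
\DeclareMathOperator{\Sing}{Sing}
\DeclareMathOperator{\Hess}{Hess}
\DeclareMathOperator{\sgn}{sgn}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\numberwithin{equation}{section}

\begin{document}

\title[Norms of Bethe Vectors and Generic Completeness]
{Norms of Bethe Vectors and Generic Completeness of the Bethe Ansatz}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Consider the Gaudin model of any simple Lie algebra. We show that the
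Hessian of the master function at a critical point, multiplied by all
coordinates of any chosen colors, is the Shapovalov norm of an explicit
vector. With no colors chosen, this is the formula of Mukhin and
Varchenko for the norm of a Bethe vector.

Using this formula we prove that, for a generic twist, the Bethe vectors
form a basis of every tensor product of finite-dimensional irreducible
modules. Without a twist they form a basis of singular vectors as soon
as one highest weight avoids a hypersurface. We also prove that no
weight has to be excluded if the other weights are minuscule and the
marked points are generic.
\end{abstract}

\maketitle

\section{Introduction}

The Gaudin model attaches to a simple Lie algebra $\g$, a tensor product
$V=V_{\La_1}\otimes\dots\otimes V_{\La_n}$ of highest weight modules,
and distinct numbers $z_1,\dots,z_n$ the commuting operators
\[
K_s=\sum_{s'\ne s}\frac{\Omega^{(s,s')}}{z_s-z_{s'}},
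\qquad s=1,\dots,n,
\]
where $\Omega$ is the Casimir element. An element $\chi$ of the Cartan
subalgebra defines the twisted model, with hamiltonians
$K_s+\chi^{(s)}$. The Bethe ansatz produces eigenvectors by evaluating
the weight function $\omega$ of \cite{SV} at the critical points of a
master function $\Phi_\chi$. One wants to know whether these vectors are
non-zero and whether there are enough of them.

For $\g=sl_{r+1}$ and $\Phi=\Phi_0$, Mukhin and Varchenko \cite{MV1}
proved that
\begin{equation}\label{old}
S(\omega(t,z),\omega(t,z))=\Hess_t\log\Phi(t,z)
\end{equation}
at a non-degenerate critical point, $S$ being the Shapovalov form. They
also proved that for generic $z$ the Bethe ansatz is complete in tensor
products of first and last fundamental $sl_{r+1}$-modules, and of
fundamental $sl_4$-modules. Varchenko extended \eqref{old} to all $\g$
in \cite{V1}, and showed in \cite{V2} that an isolated critical point
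gives a non-zero vector. A version of \eqref{old} for cyclotomic models
defined by diagram automorphisms is proved in \cite{VaY}.

The spectrum of the model is now known to be labeled by monodromy-free
opers \cite{FFR,R2}. An oper need not come from a critical point,
because the would-be coordinates of the critical point may collide with
one another or with the $z_s$. Indeed, there are weights for which the
Bethe ansatz is incomplete for all $z$, see \cite{MV3}. To our
knowledge, for finite-dimensional modules completeness has been proved
only in special families. Besides those of \cite{MV1}, they include
$sl_2$-modules \cite{ScV}, vector representations in the classical
types and in type $G_2$ \cite{LMV,LM}, and vector representations of
$gl_N$ with a generic twist, see \cite{MTV}. That the Bethe ansatz gives
all eigenvectors for a generic twist is stated as a conjecture in the
introduction to \cite{FFR}; see also \cite{FFT}.

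\bigskip

In this paper $\g$ is an arbitrary simple Lie algebra. Each variable
$t_a$ has a color $c(a)\in\{1,\dots,r\}$. For every set $A$ of colors we
construct a vector $\omega^A$, with $\omega^\emptyset=\omega$, such that
at critical points
\begin{equation}\label{new}
S(\omega^A(t,z),\omega^A(t,z))=
\Big(\prod_{c(a)\in A}t_a\Big)\ \Hess_t\log\Phi(t,z).
\end{equation}
For dominant integral weights, $\omega^A$ lies in a space on which $S$
is positive semi-definite.

From \eqref{new} we derive the conjecture just mentioned. For arbitrary
dominant integral $\La_1,\dots,\La_n$, arbitrary distinct
$z_1,\dots,z_n$, and $\chi$ outside a hypersurface, the Bethe vectors
form a basis of $V$ (Theorem \ref{twisted}). In the untwisted model of
\cite{MV1}, the Bethe ansatz is complete in $V_{\La_0}\otimes V$ for all
dominant integral $\La_0$ outside a hypersurface
(Theorem \ref{untwisted}). We do not compute the hypersurface; by
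\cite{MV3} it cannot be omitted in general. If $\La_1,\dots,\La_n$ are
minuscule, then completeness holds for every dominant integral $\La_0$
and generic $z$ (Theorem \ref{minuscule}). This covers all fundamental
$sl_{r+1}$-modules, the spin modules, and the minuscule modules of $E_6$
and $E_7$.

\bigskip

The main task is to exclude collisions for generic $\chi$. A collision
away from the marked points escapes to infinity when $\chi$ approaches a
suitable root hyperplane, and the possible limits turn out to have no
collisions. A collision at a marked point can be perturbed into a
critical point for which the two sides of \eqref{new} would have
opposite signs. The two substantial results that we quote are the
cyclotomic Bethe ansatz of Vicedo and Young and the count of opers by
Feigin, Frenkel and Rybnikov (Theorems \ref{VY} and \ref{FFR}).

\bigskip

Section 2 fixes notation, and Section 3 recalls the scalar products of
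Bethe vectors. Formula \eqref{new} is proved in Section 4. Section 5
translates opers into tuples of polynomials, and Section 6 shows that
their roots do not collide. Completeness for generic parameters is
proved in Section 7, and for minuscule weights in Section 8.

\section{Bethe Vectors}

\subsection{Notation}
Let $\g=\n_-\oplus\h\oplus\n_+$ have simple roots $\al_1,\dots,\al_r$,
coroots $H_i$, fundamental weights $\varpi_i$, and Weyl group $W$. Put
$\rho=\sum\varpi_i$ and $w\cdot\la=w(\la+\rho)-\rho$. Normalize the
invariant form by $(\al,\al)=2$ for short roots. For $\chi\in\h^*$ write
$\chi_i=\langle\chi,H_i\rangle$. Colors $i,j$ are \emph{adjacent} if
$(\al_i,\al_j)<0$.

Multiply both Chevalley generators $E_i,F_i$ by a positive number so
that $[E_i,F_i]$ acts on vectors of weight $\la$ by $(\la,\al_i)$. Let
$\tau$ be the anti-involution of $\g$ fixing $\h$ and exchanging $E_i$
with $F_i$. The irreducible module $V_\la$ with highest weight vector
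$v_\la$ carries the Shapovalov form, determined by $S(v_\la,v_\la)=1$
and $S(Xv,v')=S(v,\tau(X)v')$. We also write $S$ for the product form on
$V=V_{\La_1}\otimes\dots\otimes V_{\La_n}$. If the $\La_s$ are dominant
integral, then $S(v,\bar v)>0$ for $v\neq0$. Let $V[\nu]$ be the weight
subspace of weight $\nu$, and $\Sing V[\nu]$ its subspace killed by
$\n_+$.

\subsection{Master functions and the weight function}
Fix $\bl=(l_1,\dots,l_r)$ and put $l=\sum l_i$. Take variables
$t_1,\dots,t_l$, of which $l_i$ have color $c(a)=i$. Put
\[
\beta_a=\al_{c(a)},\qquad \nu=\sum_s\La_s-\sum_a\beta_a .
\]
Give the linear function $f=t_a-z_s$ the weight $m_f=(\La_s,\beta_a)$,
and $f=t_a-t_b$, $a<b$, the weight $m_f=-(\beta_a,\beta_b)$. Functions
of weight zero are discarded. The \emph{master function} is
\[
\Phi_\chi(t,z)=\exp\Big(-\sum_a(\chi,\beta_a)t_a\Big)\prod_f f^{-m_f}.
\]
Up to a factor independent of $t$, the function $\Phi=\Phi_0$ is that of
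\cite{MV1}. A \emph{critical point} is a point at which all $f$ are
non-zero and
\begin{equation}\label{BAE}
(\chi,\beta_a)+\sum_s\frac{(\La_s,\beta_a)}{t_a-z_s}
-\sum_{b\ne a}\frac{(\beta_a,\beta_b)}{t_a-t_b}=0,\qquad a=1,\dots,l.
\end{equation}
The group $\Sigma_\bl$ of color preserving permutations acts freely on
the critical set.

Let $J$ run over all distributions of $1,\dots,l$ into $n$ ordered
lists. To the $s$-th list $(a_1,\dots,a_k)$ assign
\[
F_{c(a_1)}\cdots F_{c(a_k)}v_{\La_s}\qquad\text{and}\qquad
\frac1{(t_{a_1}-t_{a_2})\cdots(t_{a_{k-1}}-t_{a_k})(t_{a_k}-z_s)} .
\]
Let $F_Jv$ be the tensor product of the vectors and $\omega_J$ the
product of the fractions. The \emph{weight function} is
$\omega(t,z)=\sum_J\omega_J\,F_Jv\in V[\nu]$. It is
$\Sigma_\bl$-invariant and has no poles on the discarded hyperplanes
\cite[Lemma 2.1]{MV1}. Its values at critical points are the
\emph{Bethe vectors}. They are eigenvectors of the hamiltonians,
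including the higher ones \cite{RV,FFT}. For $\chi=0$ they lie in
$\Sing V[\nu]$, see \cite{RV}.

\begin{lemma}\label{finite}
The critical set is finite in each of the following cases:
\begin{enumerate}
\item[(i)] $(\chi,\sum_{a\in I}\beta_a)\neq0$ for all non-empty
$I\subset\{1,\dots,l\}$;
\item[(ii)] $\chi=0$ and $\La_1,\dots,\La_n,\nu$ are dominant integral.
\end{enumerate}
\end{lemma}

\begin{proof}
Suppose that along a sequence of critical points the $t_a$, $a\in I$,
tend to infinity and the other coordinates stay bounded. Summing
\eqref{BAE} over $I$ gives $(\chi,\sum_I\beta_a)=0$ in the limit. So in
case (i) the critical set is bounded and constructible, hence finite.
Case (ii) is \cite[Lemma 2.1]{MV2}, see \cite[Section 5.2]{MV1}.
\end{proof}

\section{Scalar Products of Bethe Vectors}

For $\chi=0$ the results of this section are essentially contained in
\cite{SV,V1,V2}. We prove them in the form needed below. Consider the
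$l\times l$ matrix
\begin{equation}\label{B}
B(t,t')=\sum_f m_f\,\frac{df\otimes df}{f(t)f(t')} .
\end{equation}
Then $\det B(t,t)=\Hess_t\log\Phi_\chi$, and the gradient $G$ of
$\log\Phi_\chi$ satisfies
\begin{equation}\label{Bez}
G(t)-G(t')=B(t,t')(t-t').
\end{equation}
In particular, $\det B(t,t')=0$ if $t\neq t'$ are critical points.

\begin{lemma}\label{det}
For arbitrary weights,
$S(\omega(t,z),\omega(t',z))=\sum_{\pi\in\Sigma_\bl}\det B(t,\pi t')$.
\end{lemma}

\begin{proof}
Let $T$ be a forest with roots $z_1,\dots,z_n$ and further vertices
$1,\dots,l$. Let $p(a)$ be the parent of $a$, and put $t_{p(a)}=z_s$ if
the parent is $z_s$. Regard $z_s$ as the last entry of the $s$-th list.
Say that $J$ is compatible with $T$ if each $a$ is in the same list as
its parent and precedes it. Then
\begin{equation}\label{tree}
\sum_{J\text{ compatible with }T}\omega_J=\prod_a\frac1{t_a-t_{p(a)}} .
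\end{equation}
Indeed, inserting a leaf $a$ between consecutive entries $b,b'$
multiplies $\omega_J$ by $(t_a-t_{b'})^{-1}-(t_a-t_b)^{-1}$. Inserting
it before the first entry $b'$ multiplies $\omega_J$ by
$(t_a-t_{b'})^{-1}$. The sum over the positions before $p(a)$
telescopes, and \eqref{tree} follows by induction.

Moving the operators $E_i$ to the right, we get
\[
S(\omega(t,z),\omega(t',z))=\sum_\pi\sum_{J,J'}
\omega_J(t)\,\omega_{J'}(\pi t')
\prod_a\Big(\La_{s(a)}-\sum_b\beta_b,\ \beta_a\Big).
\]
Here each $a$ lies in the list with the same number $s(a)$ in $J$ and
$J'$, and $b$ runs over the indices that follow $a$ in both. Expanding
the product amounts to choosing a forest compatible with $J$ and $J'$.
By \eqref{tree}, the term of $\pi$ is the sum over forests of the
products of $m_f/(f(t)f(\pi t'))$ over their edges. By the
Cauchy--Binet formula this is $\det B(t,\pi t')$.
\end{proof}

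\begin{corollary}\label{basic}
\begin{enumerate}
\item[(i)] Bethe vectors of different orbits are orthogonal, and
$S(\omega,\omega)=\Hess_t\log\Phi_\chi$ at every critical point.
\item[(ii)] The Bethe vector of an isolated critical point is non-zero.
\item[(iii)] Let the $\La_s$ be dominant integral and $z,\chi$ real.
Then an isolated critical point has positive Hessian, and its orbit is
stable under complex conjugation.
\end{enumerate}
\end{corollary}

\begin{proof}
Part (i) follows from Lemma \ref{det} and \eqref{Bez}. Let $t^0$ be
isolated, and let $\mathcal I=(G_1,\dots,G_l)$ in the local ring at
$t^0$. By \eqref{Bez} and Cramer's rule,
$\det B(t,\pi t^0)\in\mathcal I$ for $\pi\ne1$. If $\omega(t^0,z)=0$,
then Lemma \ref{det} gives $\det B(t,t^0)\in\mathcal I$ as well. But
$G(t)=B(t,t^0)(t-t^0)$, so the Grothendieck residue of
$\det B(t,t^0)\,dt/(G_1\cdots G_l)$ equals $1$ by the transformation
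law \cite[Chapter 5]{GH}. This proves (ii). In (iii) we have
$S(\omega(t,z),\omega(\bar t,z))>0$ by (ii), and (i) applies.
\end{proof}

We say that the Bethe ansatz is \emph{complete} in a subspace
$U\subset V[\nu]$ if there are exactly $\dim U$ orbits of critical
points, all non-degenerate, and their Bethe vectors form a basis of $U$.

\begin{corollary}\label{criterion}
Suppose that the critical set is finite, all Bethe vectors lie in $U$,
and there are at least $\dim U$ non-degenerate orbits. Then the Bethe
ansatz is complete in $U$.
\end{corollary}

\begin{proof}
Any $\dim U$ non-degenerate orbits give an orthogonal basis with
non-zero norms. A further orbit would give a non-zero vector of $U$
orthogonal to this basis.
\end{proof}

The existence of at least $d$ non-degenerate orbits is a constructible
condition on the parameters, and it is open by the implicit function
theorem. So if it holds at one point of an irreducible parameter space,
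it holds on a non-empty Zariski open subset.

\section{The Hessian Multiplied by Coordinates}

\subsection{The norm formula}
In this section $\chi=0$. Fix $A\subset\{1,\dots,r\}$. Let $\sigma$ be
the automorphism of $\g$ which changes the signs of $E_i,F_i$ for
$i\in A$ and fixes the other generators. Its fixed subalgebra
$\g^\sigma$ is reductive and contains $\h$. Let $\rho^\sigma$ be the
half-sum of the positive roots of $\g^\sigma$, and put
$\delta=\rho-\rho^\sigma$.

Assume that $z_s\neq0$, and choose square roots $\zeta_s^2=z_s$,
$\xi_a^2=t_a$. Define
\[
\psi(\xi,\zeta)=\sum_{\ep\in\{\pm1\}^l}\sgn(\ep)\,\omega(\ep\xi,\zeta),
\qquad \sgn(\ep)=\prod_{c(a)\notin A}\ep_a .
\]
Add one more point $\zeta_0=0$ carrying the module $V_\delta$, and put
\[
\omega^A(t,z)=2^{-l}\prod_{c(a)\notin A}\xi_a^{-1}\cdot
\psi(\xi,(0,\zeta_1,\dots,\zeta_n))\ \in\ V_\delta\otimes V .
\]
This function is even in each $\xi_a$. So for fixed $\zeta$ it is a
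$\Sigma_\bl$-invariant rational function of $t$. If $A=\emptyset$, then
$\delta=0$, and summing over the signs from the beginning of each list
gives $\omega^\emptyset=\omega$.

\begin{theorem}\label{norm}
\begin{enumerate}
\item[(i)] Formula \eqref{new} holds at every critical point of $\Phi$
with non-zero coordinates.
\item[(ii)] The function $\omega^A$ takes values in
$U(\g^\sigma)v_\delta\otimes V$. If the $\La_s$ are dominant integral,
then $S(v,\bar v)\ge0$ on this space.
\end{enumerate}
\end{theorem}

\noindent{\bf Example.}
Let $\g=sl_3$, $(\La_1,\La_2)=(\varpi_1,\varpi_2)$, $\bl=(1,1)$,
$A=\{1,2\}$, and $d=(z_2-z_1)/3$. The critical point is
$t=(z_1+d,z_1+2d)$, with Hessian $3/d^4$. The vector $\omega^A$ is a sum
of four orthogonal terms with norms $z_1z_2/d^4$, $t_1^2/d^4$,
$t_2^2/d^4$, $1/d^2$. The last term contains $[F_1,F_2]v_\delta$. The
four norms add up to $3t_1t_2/d^4$.

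\subsection{The cyclotomic arrangement}
Consider the linear functions
\[
\xi_a\pm\zeta_s,\qquad \xi_a\pm\xi_b,\qquad \xi_a
\]
with weights $(\La_s,\beta_a)$, $-(\beta_a,\beta_b)$,
$-2(\delta,\beta_a)$, respectively. Let
$\widetilde\Phi=\prod f^{-m_f}$, and let $\widetilde B$ be the
corresponding matrix \eqref{B}. For an orthonormal basis $(X_k)$ of $\g$
put $\Omega_\sigma=\sum X_k\otimes\sigma X_k$ and
\[
\widetilde K_s=\sum_{s'\ne s}
\Big(\frac{\Omega^{(s,s')}}{\zeta_s-\zeta_{s'}}
+\frac{\Omega_\sigma^{(s,s')}}{\zeta_s+\zeta_{s'}}\Big)
+\frac1{2\zeta_s}\sum_k(X_k\,\sigma X_k)^{(s)} .
\]
These operators are symmetric for $S$, since $\tau$ preserves the
invariant form and commutes with $\sigma$. We use the case of an inner
involution in the main result of Vicedo and Young. In their notation
$T=2$ and $\la_0=\rho-2\delta$.

\begin{theorem}[\cite{ViY}]\label{VY}
Let $\La_1,\dots,\La_n\in\h^*$ be arbitrary, and let $\xi$ be a critical
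point of $\widetilde\Phi$ such that all $t_a,z_s$ are distinct and
non-zero. Then
\[
\widetilde K_s\,\psi(\xi,\zeta)=
\Big(C_s-\sum_a\frac{2\zeta_s(\La_s,\beta_a)}{z_s-t_a}\Big)
\psi(\xi,\zeta),
\]
where the number $C_s$ does not depend on $\xi$.
\end{theorem}

\begin{lemma}\label{cyc}
We have an identity of rational functions
\[
S(\psi(\xi,\zeta),\psi(\xi',\zeta))=
\sum_{\pi\in\Sigma_\bl}\sum_\ep\sgn(\ep)\det\widetilde B(\xi,\ep\pi\xi').
\]
\end{lemma}

\begin{proof}
Denote the right hand side by $Z$. Let $\widetilde B^0$ and $Z^0$ be the
matrix and the sum obtained by omitting all functions $\xi_a\pm\zeta_s$.
They do not depend on $\zeta$ or on the $\La_s$. We prove, by induction
on $l\geq1$, both the lemma and the identity $Z^0=0$.

Expand $\det\widetilde B$ by the Cauchy--Binet formula, as a sum over
sets of $l$ functions with independent differentials. Given such a set,
join $a$ and $b$ if it contains $\xi_a\pm\xi_b$. A connected component
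with $k$ vertices involves exactly $k$ functions. So a component
involving some $\xi_a\pm\zeta_s$ is a tree rooted at $\zeta_s$. Up to
sign, its functions are $\ep_a\xi_a-\zeta_s$ and
$\ep_b\xi_b-\ep_{p(b)}\xi_{p(b)}$ for a unique choice of signs at its
vertices. Collecting the remaining components in a set $I$, we obtain
\[
\det\widetilde B(\xi,\xi')=\sum_I\det\widetilde B^0_I(\xi,\xi')
\sum_{\ep\in\{\pm1\}^{I^c}}\det B_{I^c}(\ep\xi,\ep\xi').
\]
The subscripts indicate which variables are used, and $B$ is formed with
the points $\zeta_s$. Substitute this in $Z$. By Lemma \ref{det}, the
set $I=\emptyset$ contributes $S(\psi(\xi,\zeta),\psi(\xi',\zeta))$. The
full set contributes $Z^0$. For any other $I$, sum first over the signs
and permutations supported in $I$. This produces the factor $Z^0$ in
$|I|$ variables, which vanishes by induction. Thus
\begin{equation}\label{Z}
Z=S(\psi(\xi,\zeta),\psi(\xi',\zeta))+Z^0 .
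\end{equation}

Take generic $\xi,\xi'$. Choose $z_1,\La_1$ so that
$\sum_a(\La_1,\beta_a)/(z_1-t_a)$ takes different values at $t$ and
$t'$. Add $2l$ further points $z_s$. The conditions that both $\xi$ and
$\xi'$ be critical for $\widetilde\Phi$ prescribe, for each $i$, the
values of $\sum_{s>1}(\La_s,\al_i)/(x-z_s)$ at $2l_i$ distinct points.
They can be satisfied by a choice of the $\La_s$, $s>1$, because a
Cauchy matrix has full rank. For these data $Z=0$ by \eqref{Bez} applied
to $\widetilde\Phi$. Also $S(\psi(\xi,\zeta),\psi(\xi',\zeta))=0$, since
the eigenvalues of $\widetilde K_1$ in Theorem \ref{VY} differ. Hence
$Z^0=0$, and \eqref{Z} gives the lemma for all data.
\end{proof}

\subsection{Proof of Theorem \ref{norm}}
Apply Lemma \ref{cyc} with an additional point $\zeta_0$ of weight
$\delta$, and put $\zeta_0=0$. The total weight of the function $\xi_a$
becomes zero, and $\widetilde\Phi$ becomes $\Phi(\xi^2,z)$. Let
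$t=\xi^2$ be critical and $\xi'=\xi$. The points $\ep\pi\xi$ are
distinct critical points, so only one term of the sum survives. It is
\[
\det\widetilde B(\xi,\xi)=\prod_a(2\xi_a)^2\cdot\Hess_t\log\Phi .
\]
This proves (i).

For $I\subset\{1,\dots,l\}$ let $\psi_I\in U(\n_-)$ be given by the
formula for $\psi$ with the variables $\xi_a$, $a\in I$, and the single
point $0$. The first tensor factors in $\omega^A$ are the vectors
$\psi_Iv_\delta$. The substitution $\ep\to-\ep$ shows that $\psi_I=0$ if
$I$ has an odd number of elements with colors in $A$. So
$\sigma\psi_I=\psi_I$ for all $I$. Formula \eqref{tree} for two chains
with a common root shows that the coproduct of $\psi_I$ is
$\sum_{I'\subset I}\psi_{I'}\otimes\psi_{I\setminus I'}$. Introduce
commuting variables $x_a$ with $x_a^2=0$. Then
$\sum_I\psi_I\prod_{a\in I}x_a$ is group-like. Its logarithm is
primitive and $\sigma$-invariant, so it has coefficients in
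$\n_-\cap\g^\sigma$. Hence $\psi_I\in U(\g^\sigma)$.

For a simple root $\beta$ of $\g^\sigma$, the number
$\langle\delta,\beta^\vee\rangle=\langle\rho,\beta^\vee\rangle-1$ is a
non-negative integer. Thus $U(\g^\sigma)v_\delta$ is a highest weight
$\g^\sigma$-module with real dominant integral highest weight. The form
$S$ restricts to its Shapovalov form. That form is pulled back from the
finite-dimensional irreducible quotient, where it is positive definite.
This proves (ii). \qed

\begin{corollary}\label{hull}
Let the $\La_s$ be dominant integral and the $z_s$ real. Then every real
coordinate of an isolated critical point of $\Phi$ lies in
$[\min z_s,\max z_s]$.
\end{corollary}

\begin{proof}
Move the origin to a real point $x<\min z_s$ different from all $t_a$.
Then the $\zeta_s$ are real. By Corollary \ref{basic}(iii), the vector
$\omega^{\{i\}}$ is real and the Hessian is positive. Theorem \ref{norm}
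gives $\prod_{c(a)=i}(t_a-x)\geq0$. This real polynomial in $x$ has
simple roots, so it has none below $\min z_s$. For the other bound,
change the signs of $t$ and $z$.
\end{proof}

For $sl_{r+1}$ the corollary also follows from the positivity theorem of
Karp and Purbhoo \cite{KP}.

\section{Opers and Tuples of Polynomials}

The relation between Bethe equations and Miura opers is taken from
\cite{F,FFT}, and the reproduction procedure from \cite{MV2,MV4}.
Throughout, $\mu$ is a dominant integral weight.

\subsection{Local conditions}
Consider the Langlands dual Lie algebra, with Cartan subalgebra $\h^*$
and Chevalley generators $\check e_i,\check f_i$. Let $N_\pm,B_\pm$ be
the standard subgroups of its adjoint group. To a meromorphic
$\h^*$-valued function $u(x)$ assign the connection
\[
\nabla_u=\partial+\sum_i\check f_i-u .
\]
By \cite{DS}, it is $N_+$-gauge equivalent to a unique connection
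$\partial+\sum\check f_i+\sum_{j=1}^rM_j(u)p_j$, where the $p_j$ are a
fixed homogeneous basis of the Kostant slice. Each $M_j$ is a
differential polynomial over $\Q$, homogeneous of some degree $k_j$ if
$\deg u=\deg\partial=1$. The restrictions $P_j$ of the $M_j$ to
constants freely generate $\C[\h^*]^W$.

We say that $u$ has \emph{type $\mu$ at $p$} if $u-\la/(x-p)$ is
holomorphic at $p$ for some $\la\in W\cdot\mu$, and $\nabla_u$ has
trivial monodromy around $p$. In that case there are non-zero
meromorphic functions $\varphi_i$ near $p$, unique up to constant
factors, with $\varphi_i'/\varphi_i=\langle u,H_i\rangle$.

\begin{lemma}\label{local}
\begin{enumerate}
\item[(i)] The function $u$ has type $\mu$ at $p$ if and only if the
monodromy is trivial and $M_j(u)-M_j(\mu/(x-p))$ has a pole of order
less than $k_j$ for all $j$.
\item[(ii)] Let $u$ have type $\mu$ at $p$, with residue $\la$. Then
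$\varphi_i$ has zero residue. If $g'=\varphi_i$, then
$\tilde u=u-\al_ig'/g$ has type $\mu$ at $p$. If
$m=-\langle\la+\rho,H_i\rangle>0$, then $g$ has a pole of order $m$, and
$\tilde u$ has residue $s_i\cdot\la=\la+m\al_i$.
\item[(iii)] The function $u$ has type $0$ at $p$ if and only if all
$M_j(u)$ are holomorphic at $p$.
\item[(iv)] Let $L$ be the root subsystem obtained by deleting a node
$k$, and $u_L$ the orthogonal projection of $u$ to its span. If $u$ has
type $0$ at $p$, then $u_L$ has type $\mu'$ for some dominant integral
weight $\mu'$ of $L$. If the residue of $u$ does not involve $\al_k$,
then $\mu'=0$.
\end{enumerate}
\end{lemma}

\begin{proof}
Let $p=0$. If $u$ has a pole of order $d>1$ with leading coefficient
$a$, then $P_j(a)\ne0$ for some $j$, and $M_j(u)$ has a pole of order
$dk_j$. If $u$ has at most a simple pole, with residue $\la$, then the
coefficients of $x^{-k_j}$ are those of $M_j(\la/x)$. The gauge
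transformation $x^\rho$ takes $\nabla_{\la/x}$ to
$\partial+(\sum\check f_i-\la-\rho)/x$. So, by Kostant's slice theorem,
these coefficients determine and are determined by the orbit
$W(\la+\rho)$. This gives (i).

A diagonal gauge transformation takes $\nabla_u$ to
$\partial+\sum\varphi_i\check f_i$. Its monodromy lies in $N_-$, and the
image in $N_-/[N_-,N_-]$ is given by the residues of the $\varphi_i$.
The gauge transformation $\exp((g'/g)\check e_i)$ takes $\nabla_u$ to
$\nabla_{\tilde u}$, so $M_j(\tilde u)=M_j(u)$. Finally, $\varphi_i$ has
order $\langle\la,H_i\rangle=-m-1$. This gives (ii).

If $u$ has type $0$, then repeated use of (ii) makes it holomorphic
without changing the $M_j$. The converse follows from (i). This gives
(iii).

The monodromy for $u_L$ is the image of the monodromy above under the
projection of $N_-$ to the Levi subgroup. The residue is $w\rho-\rho$,
and $w\rho$ is regular and integral for $L$. Moreover,
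\begin{equation}\label{inv}
\rho-w\rho=\sum_{\beta>0,\ (w\rho,\beta)<0}\beta ,
\end{equation}
where the number of terms is the length of $w$. If this sum does not
involve $\al_k$, then $w$ lies in the Weyl group of $L$. This gives
(iv).
\end{proof}

\subsection{Admissible tuples}
A tuple $y=(y_1,\dots,y_r)$ of monic polynomials is \emph{admissible for
$(\mu,\chi)$} if
\begin{equation}\label{u}
u=\chi+\frac\mu x-\sum_i\al_i\frac{y_i'}{y_i}
\end{equation}
has type $\mu$ at $0$ and type $0$ at all other points of $\C$. Then
\[
\varphi_i=e^{\chi_ix}\,x^{\langle\mu,H_i\rangle}
\prod_jy_j^{-\langle\al_j,H_i\rangle}.
\]
The \emph{weight} of $y$ is $\mu-\sum(\deg y_i)\al_i$. Every rational
function with these types and with $u(\infty)=\chi$ has the form
\eqref{u}, because $\mu-w\cdot\mu$ and $-w\cdot0$ are sums of simple
roots. Admissibility is preserved by field automorphisms of $\C$, since
trivial monodromy at a regular singular point means that there is a
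fundamental solution in formal Laurent series.

Call $y$ \emph{good at $p$} if every $y_i$ has at most a simple zero at
$p$ and no two polynomials of adjacent colors vanish at $p$. Otherwise
call $p$ \emph{bad}. If $y$ is good at a root $t_a\ne0$ of $y_i$, then
the vanishing of the residue of $\varphi_i$ at $t_a$ is equation
\eqref{BAE} with $n=1$, $z_1=0$, $\La_1=\mu$. We call this $\Phi_\chi$
the \emph{one-point master function}.

Let $y$ be admissible, of weight $\nu$, and let $\chi_i\neq0$. Since
$\varphi_i$ has no residues, integration by parts gives an
antiderivative $g$ with $e^{-\chi_ix}g$ rational. This rational function
has degree $\langle\nu,H_i\rangle$ at infinity. By Lemma
\ref{local}(ii),
\begin{equation}\label{rep}
g=\mathrm{const}\cdot e^{\chi_ix}\,\tilde y_i/y_i ,
\end{equation}
where $(y_1,\dots,\tilde y_i,\dots,y_r)$ is admissible for
$(\mu,s_i\chi)$ and has weight $s_i\nu$. This is the \emph{reproduction
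in direction $i$}.

\subsection{The number of admissible tuples}
Put $\Delta(\chi)=\prod_{\gamma>0}(\chi,\gamma)$. Let $X_\mu(\chi)$ be
the set of connections
\begin{equation}\label{oper}
\partial+\sum_i\check f_i+
\sum_j\Big(P_j(\chi)+\sum_{k=1}^{k_j}c_{j,k}x^{-k}\Big)p_j
\end{equation}
with trivial monodromy and with $c_{j,k_j}x^{-k_j}=M_j(\mu/x)$.

\begin{theorem}[{\cite[Section 3]{FFR}}]\label{FFR}
Let $\Delta(\chi)\ne0$. The collections $(c_{j,k})$ occurring in
$X_\mu(\chi)$ are exactly the joint eigenvalues on $V_\mu$ of the
corresponding generators $C_{j,k}(\chi)\in U(\g)$ of the quantum shift
of argument algebra. For real $\chi$ there are $\dim V_\mu$ distinct
joint eigenvalues.
\end{theorem}

The $C_{j,k}(\chi)$ are obtained by evaluation from the Feigin--Frenkel
center, which is defined over $\Q$, and they are polynomial in $\chi$.
So the $c_{j,k}$ are integral over $\Q[\chi]=\Q[\chi_1,\dots,\chi_r]$.

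For real $\chi$ the $C_{j,k}(\chi)$ are Hermitian, cf.\
\cite[Section 2]{FFR}, so the $c_{j,k}$ are real. Indeed, the center is
the centralizer of its quadratic generator in $U(t^{-1}\g[t^{-1}])$, see
\cite{R1}, so $\tau$ preserves it. The involution $\tau$ fixes invariant
polynomials, hence the symbols of central elements, hence the whole
center. Evaluation commutes with $\tau$, so the real operators
$C_{j,k}(\chi)$ are symmetric for $S$.

\begin{lemma}\label{count}
Let $\Delta(\chi)\neq0$. The map $y\mapsto(M_j(u))$ is a bijection from
the set of admissible tuples onto $X_\mu(\chi)$. The roots of an
admissible tuple are integral over $\Q[\chi][\Delta(\chi)^{-1}]$. For
real $\chi$ there are $\dim V_\mu$ admissible tuples, and all have real
coefficients.
\end{lemma}

\begin{proof}
The map is well defined by Lemma \ref{local}. Expand
$u=\chi+\sum_{k\ge1}u_kx^{-k}$ at infinity. The coefficient of $x^{-k}$
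in $M_j(u)$ is $dP_j(\chi)(u_k)$ plus a polynomial in
$\chi,u_1,\dots,u_{k-1}$. The Jacobian of the $P_j$ is a non-zero
rational multiple of $\Delta$. So the $u_k$, and with them the power
sums of the roots of each $y_i$, are polynomials over $\Q$ in $\chi$,
$\Delta(\chi)^{-1}$ and the $c_{j,k}$. Only surjectivity remains to be
proved.

The leading coefficient of \eqref{oper} at infinity is
$\mathrm{Ad}(n_+)(\sum\check f_i-\chi)=\mathrm{Ad}(n_+n_-)(-\chi)$ with
$n_\pm\in N_\pm$. It is regular semisimple. So there is a formal
solution $F(x)x^\kappa e^{\chi x}$, where $\kappa\in\h^*$ and $F$ is a
group-valued series in $1/x$ with $F(\infty)=n_+n_-$. The monodromy is
conjugate to $S_-S_+e^{2\pi i\kappa}$, where the Stokes multipliers
$S_\pm$ lie in opposite unipotent subgroups normalized by the torus, and
$F$ converges if $S_\pm=1$; see \cite[Section 2]{B}. The monodromy is
trivial, so all three factors are trivial. Thus $F$ is holomorphic on
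$\mathbb P^1\setminus\{0\}$. It is rational, since $0$ is a regular
singular point.

As $F(\infty)\in N_+B_-$, we can write $F=F_+F_-$ with rational
$F_+\in N_+$, $F_-\in B_-$ and $F_+(\infty)=n_+$. The gauge
transformation $F_+^{-1}$ gives a connection with a $B_-$-valued
fundamental solution. Such a connection has the form $\nabla_u$. Here
$u$ is rational and $u(\infty)=\chi$. By Lemma \ref{local}, $u$ has the
required types.
\end{proof}

\section{Absence of Collisions}

Call $\chi$ \emph{transcendental} if $\chi_1,\dots,\chi_r$ are
algebraically independent over $\Q$.

\begin{theorem}\label{good}
Let $\chi$ be transcendental. Then every tuple $y$ admissible for
$(\mu,\chi)$ is good at all points, and $y_i(0)\neq0$ for all $i$.
\end{theorem}

The proof occupies this section and is by induction on $r$. We assume
the theorem for simple Lie algebras of smaller rank. It then holds for
their direct sums too, since all conditions split over the summands.

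\subsection{Tuples on a root hyperplane}

\begin{lemma}\label{string}
Let $\gamma$ be a positive root. Suppose that $(\chi,\gamma)=0$ and that
$\Q(\chi)$ has transcendence degree $r-1$. Then every tuple $y$
admissible for $(0,\chi)$ is good at all points.
\end{lemma}

\begin{proof}
Put $\beta=\sum(\deg y_i)\al_i$ and assume $\beta\ne0$. We first show
that $\beta=\gamma$. The functions $M_j(u)$ are entire and bounded,
hence constant. Their coefficients of $1/x$ give $dP_j(\chi)(\beta)=0$,
and the quadratic invariant gives $(\chi,\beta)=0$. So $\beta=m\gamma$
for a positive integer $m$. If $\gamma$ is not simple, then all
$\chi_i\neq0$, and reproduction replaces $(\chi,\gamma,\beta)$ by
$(s_i\chi,s_i\gamma,s_i\beta)$. To find $m$ we may therefore assume
$\gamma=\al_j$. Then $y_j$ has simple roots by \eqref{inv}, and
$\varphi_j=y_j^{-2}$. This function has a rational antiderivative with
$m$ simple poles and a zero of order $2m-1$ at infinity. Hence $m=1$.

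\smallskip
\emph{Case 1: some $\al_k$ occurs in $\gamma$ with coefficient $1$.}
After a translation, $y_k=x$. Let $L$ be obtained by deleting the node
$k$. The numbers $\chi_j$, $j\ne k$, are algebraically independent. By
Lemma \ref{local}(iv), $u_L$ comes from an admissible tuple for $L$. By
induction, $y$ is good away from $0$, and the residue $w\cdot0$ of $u$
at $0$ is dominant for $L$. So every root in \eqref{inv} involves
$\al_k$. Their sum contains $\al_k$ once, hence $w=s_k$. Thus only $y_k$
vanishes at $0$, and $y$ is good there.

\smallskip
\emph{Case 2: no coefficient of $\gamma$ equals $1$.}
Then the highest root of the support of $\gamma$ has no coefficient $1$
either. So $\gamma$ has full support, and $\g$ has type $E_8$, $F_4$ or
$G_2$. Let $\theta$ be the highest root and $k$ the unique node with
$(\theta,\al_k)\neq0$. The coefficient of $\al_k$ in $\gamma$ is
$\langle\gamma,\theta^\vee\rangle$, which exceeds $1$ only for
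$\gamma=\theta$. In all three types $k$ has a single neighbor $j$, and
\[
\deg y_k=2,\qquad \deg y_j=3,\qquad \varphi_k=e^{\chi_kx}y_j/y_k^2 .
\]
Reproduction in direction $k$ gives a tuple for the root $\theta-\al_k$,
which is good by Case 1. In particular, $y_j$ has simple roots and is
coprime to $\tilde y_k$. By \eqref{rep},
\[
y_k\tilde y_k'-y_k'\tilde y_k+\chi_ky_k\tilde y_k=\chi_k\,y_j .
\]
A bad point of $y$ is a double root of $y_k$ or a common root of $y_k$
and $y_j$. By the last identity it is both. Moving it to $0$, we get
$y_k=x^2$ and $y_j=xq$ with $q=x^2+ax+b$. The residue of $\varphi_k$
vanishes, so
\begin{equation}\label{ab}
1+a\chi_k+b\chi_k^2/2=0 .
\end{equation}

Let $\g$ have type $E_8$ or $F_4$. The subsystem $L$ obtained by
deleting $k$ spans $\theta^\perp$. By Lemmas \ref{local}(iv) and
\ref{count}, $a$ and $b$ are integral over $\Q[\chi][\Delta_L^{-1}]$,
where $\Delta_L$ is the product $\Delta$ for $L$. This ring is a
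localized polynomial ring, hence integrally closed. By \eqref{ab},
$\chi_k$ is a unit in it. So the projection of $\al_k$ to $\theta^\perp$
is proportional to a root of $L$. But, up to sign, this projection is
the minuscule weight of $L=E_7$ or the third fundamental weight of
$L=C_3$. Neither is proportional to a root.

Let $\g$ have type $G_2$. Then $\chi_j=-2\chi_k$, and after rescaling
$x$ we may assume $\chi_k=1$. The function $\varphi_j=e^{-2x}x^4/q^2$
has no residues, so $xq''+(2x-4)q'$ is divisible by $q$ and equals $4q$.
This gives $a=-3$, $b=3$, contradicting \eqref{ab}.
\end{proof}

\subsection{Collisions away from the origin}

\begin{lemma}\label{away}
For transcendental $\chi$, every admissible tuple is good at all
$p\neq0$.
\end{lemma}

\begin{proof}
Suppose that there are $N>0$ pairs $(y,p)$ with $y$ admissible and
$p\ne0$ bad. Let $\Pi\neq0$ be the product of the $N$ numbers $p$. It is
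fixed by all automorphisms of $\C$ over $\Q(\chi)$, so
$\Pi\in\Q(\chi)$. By Lemma \ref{count}, $\Pi\in\Q[\chi][\Delta^{-1}]$.
Doubling $\chi$ halves all roots of admissible tuples. Applying an
automorphism of $\C$ that sends $\chi$ to $2\chi$, we get
$\Pi(2\chi)=2^{-N}\Pi(\chi)$. So $\Pi$ is not a polynomial, and it has a
pole along some hyperplane $(\chi,\gamma)=0$.

Extend the valuation of this hyperplane to the field generated by $\chi$
and the roots of all admissible tuples. For some pair $(y,p)$, the
number $p$ has negative valuation. Embed the residue field in $\C$ and
reduce the function $u(x+p)$, using the Gauss valuation on rational
functions of $x$. A fraction $1/(x-a)$ reduces to $0$ if $a$ has
negative valuation, and otherwise to $1/(x-a^*)$, where $a^*$ is the
reduction of $a$. The result is
\[
u^*=\chi^*-\sum_i\al_i\,(y_i^*)'/y_i^* .
\]
The tuple $y^*$ is bad at $0$, because orders of vanishing can only
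increase.

Reduction commutes with differentiation. In
$M_j(u)(x+p)=P_j(\chi)+\sum c_{j,k}(x+p)^{-k}$ the $c_{j,k}$ have
non-negative valuation. Hence $M_j(u^*)=P_j(\chi^*)$. By Lemma
\ref{local}(iii), $y^*$ is admissible for $(0,\chi^*)$. This contradicts
Lemma \ref{string}.
\end{proof}

\subsection{Extremal weights}
Automorphisms of $\C$ act transitively on transcendental weights. So for
the rest of the section we may assume that $\chi$ is transcendental and
real, with all $\chi_i>0$.

\begin{lemma}\label{extremal}
For every dominant integral $\La$ and every $w\in W$, the one-point
master function with $\La_1=\La$ and $\nu=w\La$ has a non-degenerate
critical point whose orbit is stable under conjugation.
\end{lemma}

\begin{proof}
Start with the tuple $(1,\dots,1)$, which is admissible for
$(\La,w^{-1}\chi)$. Apply reproductions along a reduced word for $w$.
Since $\chi$ is strictly dominant, the current twist $\chi'$ satisfies
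$\chi'_i<0$ before each step in direction $i$.

We claim that the polynomials never vanish on $[0,\infty)$. If this
holds before a step, then $\varphi_i$ is continuous on $[0,\infty)$,
positive for $x>0$, and exponentially decreasing. So
$g(x)=-\int_x^\infty\varphi_i<0$ for $x\ge0$, and \eqref{rep} gives the
claim after the step.

The last tuple is good by Lemma \ref{away}, so its roots form a critical
point. Now apply Lemma \ref{finite}(i) and Corollary \ref{basic}(iii).
\end{proof}

\subsection{Collisions at the origin}
Suppose that $y$ is admissible for $(\mu,\chi)$ and that some $y_i$
vanishes at $0$. Put $l_i=\deg y_i$. The tuple $y$ is real and is good
away from $0$. We will construct a critical point contradicting
Corollary \ref{hull}. First we resolve the collision by adding a small
external field to the Bethe equations. Then we produce this field by
marked points placed far to the left.

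By a \emph{field} we mean a real $\h^*$-valued polynomial $\eta(x)$ with
$\deg\langle\eta,H_i\rangle<l_i$ for all $i$.

\begin{lemma}\label{unfold}
Arbitrarily close to $(y,0)$ there is a pair $(\hat y,\eta)$, consisting
of a real monic tuple of the same degrees and a field, with the
following properties. The tuple $\hat y$ is good everywhere, has no root
at $0$, and has a positive root. Its roots $t_a$ satisfy the one-point
equations \eqref{BAE} with $(\chi,\beta_a)$ replaced by
$(\chi+\eta(t_a),\beta_a)$.
\end{lemma}

\begin{proof}
Fix small disjoint closed discs of equal radius around the distinct
roots of $y$, and let $D$ be the disc around $0$. The residue $\la$ of
$u$ at $0$ is not $\mu$, so $m=-\langle\la+\rho,H_i\rangle>0$ for some
$i$. Rescale $\varphi_i$ and choose a real antiderivative
$g=-x^{-m}(1+O(x))$. For small $\ep>0$, replace $u$ on $D$ by
\[
u-\al_i\,\big(\log(1+\ep g)\big)' .
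\]
By Lemma \ref{local}(ii), applied to $g+1/\ep$, the types at all points
of $D$ are unchanged. The residue at $0$ becomes $\la+m\al_i$. There
appear $m$ poles with residue $-\al_i$, asymptotic to the $m$-th roots
of $\ep$. One of them is positive.

Repeat this step, each time with a much smaller $\ep$, until the residue
at $0$ is $\mu$. At a later step in direction $i$, the poles of $g$ in
$D\setminus\{0\}$ are simple and are the previously created points of
color $i$. Each of these points is replaced by a nearby simple zero of
$1+\ep g$, which is real if the point was real. The points of other
colors do not change. We end with a real function $\hat u$ on $D$, close
to $u$ on $\partial D$. Its non-zero poles are close to $0$, each has
residue minus a simple root, and one is positive. The number of those of
color $i$ is the order of $y_i$ at $0$.

Define $\hat y$ by replacing the zero roots of $y$ by these poles. Put
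$\hat u=u$ on the other discs. The function
\[
\eta_0=\hat u-\chi-\mu/x+\sum_i\al_i\,\hat y_i'/\hat y_i
\]
is holomorphic on the discs, and it is small by the maximum principle.
Since $\hat u$ has type $0$ at the roots of $\hat y$, Lemma
\ref{local}(ii) gives the required equations with $\eta_0$ in place of
$\eta$. Let $\langle\eta,H_i\rangle$ be the polynomial interpolating
$\langle\eta_0,H_i\rangle$ at the roots of $\hat y_i$. It is real, and
it is small by Hermite's contour integral formula on the fixed discs.
\end{proof}

\begin{lemma}\label{realize}
Let $(\hat y,\eta)$ be as in Lemma \ref{unfold} and close enough to
$(y,0)$. Then the roots of $\hat y$ are among the coordinates of a
critical point of a master function $\Phi_\chi$ with weight $\mu$ at $0$
and dominant integral weights at some negative points.
\end{lemma}

\begin{proof}
For each $i$ take a monic polynomial $Q_i$ of degree $l+1$ with simple
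positive roots. Attach the weight $\varpi_i$ to each root of $Q_i$, and
the weight $-\varpi_i$ to each root of $Q_i+\ep$, where $\ep>0$ is
small. We may assume that all these roots $b^0_p$ are distinct and
positive. Denote the attached weights by $\nu_p$. The roots of $Q_i$ and
of $Q_i+\ep$ have the same first $l$ power sums. Therefore the map
\begin{equation}\label{mom}
b\mapsto\Big(\sum_p\langle\nu_p,H_i\rangle\,b_p^{k+1}\Big)_{1\le i\le r,\
0\le k<l_i}
\end{equation}
vanishes at $b^0$. It is a submersion there, by the Vandermonde
determinant.

Let $\La_p$ be the dominant weight in $W\nu_p$, and place it at
$z_p=-1/(hb_p)$, where $h$ is small. Take the critical point of Lemma
\ref{extremal} for $\La_p$ and $\nu_p$. Introduce distant Bethe
variables $z_p+q_{p,a}$, with $(q_{p,a})_a$ close to that critical
point. Consider equations \eqref{BAE} for the distant variables only,
regarding the roots of an arbitrary tuple $\hat y$ near $y$ as the
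remaining variables. These equations are holomorphic in $q,b,h,\hat y$
near $h=0$. At $h=0$ they split into the one-point systems. So they have
a unique local holomorphic solution $q(b,h,\hat y)$. For real data it is
stable under conjugation, up to a permutation.

The points $z_p$ and the distant variables add the term
$(\Psi(t_a),\beta_a)$ to the equation for a root $t_a$ of $\hat y$,
where
\[
\Psi(x)=\sum_p\Big(\frac{\La_p}{x-z_p}
-\sum_a\frac{\beta_{p,a}}{x-z_p-q_{p,a}}\Big).
\]
We have
\[
\frac1{x-z_p-q}=\sum_{k\ge0}(-x)^k\,h^{k+1}
\Big(\frac{b_p}{1-hb_pq}\Big)^{k+1}.
\]
Hence the remainder of $\langle\Psi,H_i\rangle$ modulo $\hat y_i$ has
the form
\[
\sum_{k<l_i}(-x)^kh^{k+1}R_{i,k}(b,h,\hat y),
\]
where $R=(R_{i,k})$ is holomorphic, real for real arguments, and equal
to the map \eqref{mom} at $h=0$.

By the implicit function theorem we can fix a small $h>0$ and a real
$b^1$ near $b^0$ such that $R(b^1,h,y)=0$ and $R$ is a submersion in $b$
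at this point. Apply the implicit function theorem again, with this $h$
fixed. For all real $(\hat y,\eta)$ near $(y,0)$ we get a real $b$ near
$b^1$ such that the remainders equal $\langle\eta,H_i\rangle$. For the
pair of Lemma \ref{unfold}, all equations \eqref{BAE} are then
satisfied.
\end{proof}

\begin{proof}[End of the proof of Theorem \ref{good}]
The critical point of Lemma \ref{realize} has a positive coordinate. It
is non-degenerate by Lemma \ref{finite}(i) and Corollary
\ref{basic}(iii). Choose dominant integral weights $\La^{(N)}$ with
$\La^{(N)}/N\to\chi$. Replace the twist by a marked point $-N$ of weight
$\La^{(N)}$. Since $\La^{(N)}/(x+N)\to\chi$ on compact sets, for large
$N$ the untwisted master function has a non-degenerate critical point
close to the given one. Its orbit is stable under conjugation, and
coordinates of the same color remain separated. So it still has a real
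positive coordinate. All marked points are non-positive, which
contradicts Corollary \ref{hull}. Hence no $y_i$ vanishes at $0$.
Together with Lemma \ref{away}, this proves the theorem.
\end{proof}

\section{Completeness for a Generic Twist or a Generic Weight}

Fix dominant integral weights $\La_1,\dots,\La_n$, distinct complex
numbers $z_1,\dots,z_n$, and $\bl$. Recall that
$\nu=\sum\La_s-\sum l_i\al_i$.

\begin{theorem}\label{twisted}
There is a non-zero polynomial $P$ on $\h^*$ such that, if
$P(\chi)\neq0$, the Bethe ansatz for $\Phi_\chi$ is complete in
$V[\nu]$. That is, $\Phi_\chi$ has exactly $\dim V[\nu]$ orbits of
critical points, all of them are non-degenerate, and their Bethe vectors
form a basis of $V[\nu]$.
\end{theorem}

\begin{proof}
Let $\chi$ be real and transcendental, and let $\mu$ be dominant
integral. By Lemma \ref{count} and Theorem \ref{good}, the one-point
master functions for $\mu$, with all possible $\bl$, have at least
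$\dim V_\mu$ orbits of critical points in total. These are
non-degenerate by Lemma \ref{finite}(i) and Corollary \ref{basic}(iii).
Their Bethe vectors are linearly independent by Corollary
\ref{basic}(i). So there are exactly $\dim V_\mu[\nu']$ orbits of each
weight $\nu'$.

Now take the twist $N\chi$. Divide the variables into $n$ groups, and
put $t_a=z_s+q_a/N$ in the $s$-th group. As $N\to\infty$, equations
\eqref{BAE} divided by $N$ tend to $n$ independent one-point systems
with twist $\chi$. Their non-degenerate solutions persist for large $N$.
This gives
\[
\sum_{\nu_1+\dots+\nu_n=\nu}\ \prod_s\dim V_{\La_s}[\nu_s]=\dim V[\nu]
\]
distinct non-degenerate orbits. So there are at least that many for all
twists in a non-empty Zariski open set. It remains to apply Lemma
\ref{finite}(i) and Corollary \ref{criterion}.
\end{proof}

\begin{theorem}\label{untwisted}
Let $z_0\notin\{z_1,\dots,z_n\}$. There is a non-zero polynomial $Q$ on
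$\h^*$ with the following property. If $\La_0$ and $\La_0+\nu$ are
dominant integral and $Q(\La_0)\neq0$, then the Bethe ansatz for the
untwisted master function with weights $\La_0,\dots,\La_n$ at
$z_0,\dots,z_n$ is complete in $\Sing(V_{\La_0}\otimes V)[\La_0+\nu]$.
\end{theorem}

\begin{proof}
Let $\La_0$ vary over the regular elements of $\h^*$. Put $\La_0=N\chi$
and make the same substitution as above. The $s$-th limiting system is
the one-point system with twist $\chi/(z_s-z_0)$. It differs from the
system with twist $\chi$ by a rescaling of the variables. Hence there
are at least $\dim V[\nu]$ non-degenerate orbits for all $\La_0$ in a
non-empty Zariski open set. A singular vector is determined by its
component in $v_{\La_0}\otimes V$, so
$\dim\Sing(V_{\La_0}\otimes V)[\La_0+\nu]\le\dim V[\nu]$. Apply Lemma
\ref{finite}(ii) and Corollary \ref{criterion}.
\end{proof}

\section{Completeness for Minuscule Weights}

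In this section $\chi=0$. A dominant integral weight $\mu$ is
\emph{minuscule} if $\langle\mu,\gamma^\vee\rangle\le1$ for all roots
$\gamma$. Then $V_\la\otimes V_\mu$ is the direct sum of the modules
$V_{\la+\kappa}$, taken over all $\kappa\in W\mu$ with $\la+\kappa$
dominant.

\begin{theorem}\label{minuscule}
Let $\La_1$ be dominant integral, let $\La_2,\dots,\La_n$ be minuscule,
and let $\nu$ be dominant. Then for generic $z$ the Bethe ansatz is
complete in $\Sing V[\nu]$.
\end{theorem}

We use the induction of \cite[Section 6]{MV1}. The explicit two-point
solutions used there are replaced by a minimization in the manner of
Stieltjes.

\begin{lemma}\label{two}
Let $\mu$ be minuscule, $\kappa\in W\mu$, and let $\la$ and $\la+\kappa$
be dominant integral. The master function with weights $\la,\mu$ at
$0,1$ and with $\sum\beta_a=\mu-\kappa$ has a non-degenerate critical
point in $(0,1)^l$.
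\end{lemma}

\begin{proof}
Consider the points of $(0,1)^l$ at which all $f$ are non-zero. Number
the coordinates so that $t_1\ge\dots\ge t_l$, and put
$\kappa_a=\mu-\beta_1-\dots-\beta_a$. Let $\mathcal D$ be the set of
points for which $\langle\kappa_{a-1},\beta_a^\vee\rangle=1$ for all
$a$. For such points all $\kappa_a$ lie in $W\mu$. The condition is
preserved by exchanging consecutive orthogonal roots, so $\mathcal D$ is
a union of chambers. It is non-empty, since $\kappa$ is reached from
$\mu$ by simple reflections that lower the weight. We show that
$|\Phi|\to\infty$ at the boundary of $\mathcal D$.

Put $t_0=1$ and $t_{l+1}=0$. For $\ep>0$, cut the sequence
$t_0,\dots,t_{l+1}$ into blocks at all gaps larger than $\ep$. For a
block, let $E$ be the sum of the weights $m_f$ of the differences of its
members. Each difference is comparable with the largest gap between its
two members. Therefore
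\begin{equation}\label{log}
\log|\Phi|=\int_0^{1/(l+1)}\sum_{\text{blocks}}E\ \frac{d\ep}\ep+O(1).
\end{equation}
For $\ep<1/(l+1)$ no block contains both $t_0$ and $t_{l+1}$. Let
$t_b,\dots,t_{b'}$ be the Bethe variables in a block. Summing over
$b\le a\le b'$, we have
\[
E=\begin{cases}
\sum(\kappa_{a-1},\beta_a)&\text{if the block contains }t_0,\\
\sum(\la+\kappa-\kappa_a,\beta_a)&\text{if it contains }t_{l+1},\\
\sum(\kappa_{a-1}-\kappa_{b-1},\beta_a)&\text{otherwise.}
\end{cases}
\]
In the first two cases every term is a positive integer. In the third
case every term is a non-negative integer, and $E=0$ forces
$\langle\kappa_{b-1},\beta_a^\vee\rangle=1$ for all $a$ in the block.
Then no two colors in the block are adjacent, because the sum of two
adjacent simple coroots is a coroot. So all weights in the block are
non-positive, and hence all are zero.

Thus $E\geq0$ always, and $E\ge1$ for a block containing two members
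whose coincidence defines a wall of $\mathcal D$. By \eqref{log},
$|\Phi|\to\infty$ at the boundary. So $|\Phi|$ attains a minimum in
$\mathcal D$. This critical point is non-degenerate by Lemma
\ref{finite}(ii) and Corollary \ref{basic}(iii).
\end{proof}

\begin{proof}[Proof of Theorem \ref{minuscule}]
We show by induction on $n$ that for generic $z$ there are at least
$\dim\Sing V[\nu]$ non-degenerate orbits. This is clear for $n=1$. Put
$z_s=\ep z'_s$ for $s<n$, with $z'$ generic, and $z_n=1$. Choose a
dominant $\la$ with $\nu-\la\in W\La_n$. Choose a non-degenerate
critical point $t'$ of weight $\la$ for the points $z'$. Let $t''$ be
the critical point of Lemma \ref{two} for $\la$, $\La_n$ and
$\kappa=\nu-\la$.

In the variables $(t'/1,t'')$, with the first group of coordinates
rescaled by $\ep$, the equations tend as $\ep\to0$ to these two
non-degenerate systems. So for small $\ep\ne0$ there is a non-degenerate
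critical point $(\ep t'+O(\ep^2),\,t''+O(\ep))$, as in
\cite[Lemma 4.2]{MV1}. The coordinates of $t''$ are non-zero, so
different choices of $\la$ and of the orbit of $t'$ give different
orbits. By induction and the decomposition of $V_\la\otimes V_{\La_n}$,
there are at least $\dim\Sing V[\nu]$ choices. Lemma \ref{finite}(ii)
and Corollary \ref{criterion} finish the proof.
\end{proof}

\end{document}
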